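\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title[Stability in codimension one for convex surfaces]{Structural stability and ergodicity in codimension one for geodesic flows of convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a hypersurface in a $C^3$-open set of positively curved metrics on the 2-sphere along which the geodesic flow is structurally stable and Bernoulli. Every metric on it has exactly one non-hyperbolic closed geodesic, a saddle-node, and the hypersurface is the locus where this saddle-node survives. It follows that the length of the shortest elliptic closed geodesic is not locally bounded among convex surfaces. The proof rests on a general stability theorem for 3-dimensional flows that are hyperbolic away from finitely many saddle-nodes.
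\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Poincar\'e \cite{Poi} expected every convex surface to carry an elliptic closed geodesic, that is, one whose Floquet multipliers lie on the unit circle. Contreras and Oliveira \cite{CO} found such a geodesic for a $C^2$-open dense set of metrics on $S^2$. Contreras and Mazzucchelli \cite{CM} then proved that the $C^2$-structurally stable geodesic flows of closed surfaces are Anosov, and Knieper and Schulz \cite{KS} deduced the same for the $C^2$-stably ergodic ones. Thus no geodesic flow of the sphere is $C^2$-stable in either sense.

This leaves a natural question: how many conditions must be imposed on a perturbation in order to recover stability on the sphere? We show that, in the $C^3$ topology, one condition is enough, even in positive curvature. This is stability in codimension one, in the spirit of Sotomayor \cite{Sot}.

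All metrics in this paper are $C^\infty$. By the solution of Weyl's problem \cite{Nir}, the positively curved ones are exactly those of the convex surfaces in $\R^3$ with positive curvature. Two flows are \emph{orbit equivalent} when a homeomorphism maps the oriented orbits of one onto those of the other. Given a $C^3$-open set of metrics $\UU$, we call \emph{hypersurface} a non-empty set $\HH=\Delta^{-1}(0)$, where $\Delta:\UU\to\R$ is $C^3$-continuous, is smooth along smooth families of metrics, and satisfies
\begin{equation}\label{e:transverse}
\tfrac{d}{dt}\big|_{t=0}\Delta(e^{2tf_1}g)>0,\qquad\forall g\in\UU,
\end{equation}
for some fixed smooth function $f_1$.

\begin{MainThm}\label{t:A}
There exist a $C^3$-open set $\UU$ of positively curved metrics on $S^2$ and a hypersurface $\HH\subset\UU$ with the following properties.
\begin{itemize}
\item[$(i)$] The geodesic flows of any two metrics in $\HH$ are orbit equivalent.
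\item[$(ii)$] Every metric in $\HH$ has exactly one non-hyperbolic closed geodesic, up to iteration and change of orientation.
\end{itemize}
\end{MainThm}

\begin{MainThm}\label{t:B}
The geodesic flow of every metric in $\HH$ has positive entropy and is Bernoulli with respect to the Liouville measure, and its closed orbits are dense in the unit tangent bundle.
\end{MainThm}

A hypersurface is crossed by an open set of one-parameter families. Ergodic convex surfaces therefore occur persistently in such families. The parameter can also be the energy of a mechanical system.

\begin{Cor}\label{c:mechanical}
There is a non-empty $C^3$-open set of pairs $(g,V)$, with $g$ a positively curved metric and $V$ a smooth function on $S^2$, such that the Hamiltonian $\frac12\|p\|_g^2+V(q)$ is ergodic on some energy level above $\max V$.
\end{Cor}

The exceptional geodesic in Theorem~\ref{t:A} is a saddle-node, and it disappears on one side of $\HH$. Hence Poincar\'e's expectation has no quantitative version. Let $\ell_{\mathrm{ell}}(g)\in(0,\infty]$ be the infimum of the lengths of the elliptic closed geodesics of $g$, degenerate ones included.

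\begin{MainThm}\label{t:C}
There is a real analytic family $g_t$, $t\in[-1,1]$, of real analytic positively curved metrics on $S^2$ such that $\ell_{\mathrm{ell}}(g_t)\to\infty$ as $t\to0^+$.
\end{MainThm}

We do not decide whether $\ell_{\mathrm{ell}}$ can be infinite on a smooth convex surface. Nor do we settle the stability conjecture in the $C^k$ topology for $k\geq3$, which predicts that codimension zero is impossible in Theorem~\ref{t:A}(i). In regularity $C^2$, Shibata \cite{Shi} and Wang \cite{Wan} recently constructed convex energy hypersurfaces and non-reversible Finsler spheres with no elliptic closed orbit.

Ergodic geodesic flows on $S^2$ were first obtained by Donnay \cite{Don} and by Burns and Gerber \cite{BGb}. The latter authors showed that ergodicity survives perturbations that are suitably constrained along three closed geodesics. These spheres have regions of negative curvature. In positive curvature, Liu, Liu, Ures, and Zhang \cite{LLUZ} obtained positive Liouville entropy.

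The closest work to ours is that of Chen and Yang \cite{CY}, who constructed a positively curved sphere with Bernoulli geodesic flow. Their metric comes from a Nash--Moser argument, and their analysis uses conditions on the infinite jet of the flow along a closed geodesic. Like us, they tune a parameter to make a periodic orbit parabolic. Our construction is different, and gives a short independent proof of their theorem. What Theorems~\ref{t:A} and~\ref{t:B} add to it is the structural stability, the control of all closed geodesics, and the persistence of these properties and of ergodicity under a single condition.

\subsection{Flows with cusps}
A \emph{cusp structure} on a closed 3-manifold consists of finitely many solid tori and a field of indefinite quadratic forms on the complement of their cores. A vector field is \emph{adapted} to it when the cores are saddle-nodes in a certain normal form and the quadratic form increases strictly along the linearized flow. The precise definitions are in Section~\ref{ss:structures}.

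\begin{MainThm}\label{t:D}
Let $X^s$, $s\in[0,1]$, be a smooth family of vector fields adapted to the same cusp structure. Then all their closed orbits other than the cores are hyperbolic. If the closed orbits of $X^0$ are dense, the flows of the $X^s$ are all orbit equivalent.
\end{MainThm}

Theorem~\ref{t:D} is modeled on Gerber's conditional stability theorem for smooth pseudo-Anosov maps \cite{Ger}, in which perturbations must preserve a jet at each singularity. Here the singularities are generic saddle-nodes, so each of them costs only one condition. The use of quadratic forms and cone fields follows Lewowicz \cite{Lew} and Wojtkowski \cite{Woj2}.

To produce an adapted geodesic flow, we start from a sphere of curvature one with three cone points, of angles $4\pi$, $\pi$, and $\pi$. All three can be smoothed in positive curvature. The first smoothing twists the space of great circles in one sense, and the other two twist it in the opposite sense about a different axis. The result is a linked twist system in the sense of Burton and Easton \cite{BE} and Wojtkowski \cite{Woj1}. It is weakly hyperbolic, except for one island of closed geodesics. A small conformal change then replaces the island by a saddle-node and makes the hyperbolicity strict.

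\subsection{Organization of the paper}
Section~\ref{s:cusps} contains the local theory of saddle-nodes. In Section~\ref{s:model} we build the linked twist metric and study its conformal perturbations. We prove Theorem~\ref{t:D} in Section~\ref{ss:proofD}, and the statements about geodesic flows in Section~\ref{ss:proofA}.

\section{Cusps}\label{s:cusps}

\subsection{Quadratic forms}\label{ss:forms}
On a surface with area form $\omega=dp\wedge dq$, our convention for Hamiltonian vector fields is $X_H=-H_q\partial_p+H_p\partial_q$. An ordered pair of transverse line fields $\ker\alpha$, $\ker\beta$ determines the \emph{normalized} indefinite form $Q=\alpha\beta$, where the local 1-forms are scaled so that $\alpha\wedge\beta=\omega$. Every indefinite form is a positive multiple of a unique normalized one.

We say that $X=X_H$ \emph{turns} $\ker\beta$ positively when $(\LL_X\beta\wedge\beta)/\omega>0$, and negatively when this function is negative. Since $X$ preserves $\omega$, we can write $\LL_X\alpha=a\alpha+b\beta$ and $\LL_X\beta=c\alpha-a\beta$. Then $\LL_XQ=c\alpha^2+b\beta^2$. Hence $\LL_XQ$ is positive definite if and only if $X$ turns $\ker\beta$ positively and $\ker\alpha$ negatively. In particular, normalizing an indefinite form preserves the property $\LL_XQ>0$. For $\beta=dq-\sigma\,dp$ one computes
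\begin{equation}\label{e:turn}
(\LL_X\beta\wedge\beta)/\omega=H_{pp}-X(\sigma)+O(|\sigma|)\qquad\text{for bounded }\sigma.
\end{equation}

Now let $X$ be a vector field on a 3-manifold $N$, transverse to a plane field $E$. Its linearized flow acts on $TN/\R X\cong E$. For a quadratic form $Q$ on $E$, we write $\LL_XQ$ for the derivative of $Q$ under this action. The condition $\LL_XQ>0$ is unchanged when $X$ is multiplied by a positive function, and on compact sets it is $C^1$-open in $X$.

\subsection{The planar cusp}
The standard cusp is the vector field
\[
Y_*=y\,\partial_x+x^2\partial_y,\qquad\text{with Hamiltonian }H_*=\tfrac13x^3-\tfrac12y^2.
\]
The dilations $\Theta_t(x,y)=(t^2x,t^3y)$ multiply area by $t^5$, and $\Theta_t^*Y_*=tY_*$. We straighten them on a double cover. Write $w=(p,q)=(r\cos\theta,r\sin\theta)$ and set
\[
\varpi(w)=\Theta_{r^{2/5}}(c(\theta)),
\]
where $c:\R/\pi\Z\to\R^2$ parametrizes the circle centered at the origin that encloses area $\pi/2$. For a suitable parametrization, $\varpi^*(dx\wedge dy)=dp\wedge dq$. The map $\varpi$ identifies $\R^2/\pm1$ with the $(x,y)$-plane, smoothly away from the origin.

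Call \emph{saddle of degree $d$} a function $r^dh(\theta)$, where $h$ is smooth and $\pi$-periodic with exactly two zeros per period, both simple. Then $H_*\circ\varpi$ is a saddle of degree $12/5$. Call a quadratic form \emph{conical} when its coefficients in $dp,dq$ are smooth $\pi$-periodic functions of $\theta$. Equivalently, it is a form on the punctured $(x,y)$-plane with $\Theta_t^*Q=t^5Q$.

\begin{Lemma}\label{l:saddle}
Let $H$ be a saddle of degree $d>2$, and $X=X_H$.
\begin{itemize}
\item[$(i)$] There is a conical form $Q$ with $\LL_XQ>0$, and every such form is indefinite.
\item[$(ii)$] Two maximal trajectories of $X$ with distinct initial points do not stay at bounded distance on their common interval of definition.
\end{itemize}
\end{Lemma}

\begin{proof}
The equations of motion are $\dot\theta=d\,r^{d-2}h(\theta)$ and $\dot r=-r^{d-1}h'(\theta)$. There are three kinds of trajectories: the origin; the rays $\{h=0\}$, which are defined on half-lines; and the trajectories with $H\neq0$. The latter are defined on bounded intervals $(t_-,t_+)$, and escape to infinity in the directions of two consecutive rays.

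For (ii), trajectories at bounded distance have the same interval of definition and the same directions of escape. For the first two kinds they thus coincide. For the third kind they lie in the same sector, where $t_+-t_-$ is a constant times $|H|^{(2-d)/d}$. So they lie on the same level curve, and coincide since they have the same $t_+$.

For (i), we first show that the linearized equation has no bounded non-zero solution along a trajectory $w(t)\neq0$. After dividing by $r^{d-2}$, this equation becomes a linear cocycle over the circle flow $\theta'=d\,h(\theta)$. Over a zero of $h$ it is given by a constant traceless matrix with the non-zero radial eigenvalue $-(d-1)h'$, so it is hyperbolic. If $H\neq0$, differentiate the family of trajectories $\lambda w(t_0+\lambda^{d-2}(t-t_0))$ at $\lambda=1$. We find that every solution is a multiple of $X(w(t))$ or of
\[
w(t)+(d-2)(t-t_0)X(w(t))
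\]
for some $t_0\in\R$. Since $|X|\asymp r^{d-1}$ dominates $r$, and $t_0$ differs from one of $t_\pm$, these solutions are unbounded.

It follows that, for some $T$, every solution of the cocycle satisfies
\[
\max\{|\xi(T)|,|\xi(-T)|\}\geq2|\xi(0)|.
\]
Otherwise, take counterexamples with $|\xi(0)|=1$ and $T\to\infty$. If they are uniformly bounded on $[-T,T]$, pass to a limit. If not, shift and normalize them at their maximum and pass to a limit. Either way we get a bounded non-zero solution. The form $Q(\xi(0))=\int_0^T(|\xi(t)|^2-|\xi(-t)|^2)\,dt$ is conical, and its derivative $|\xi(T)|^2+|\xi(-T)|^2-2|\xi(0)|^2$ is positive.

Finally, let $Q$ be any conical form with $\LL_XQ>0$. Over a zero of $h$ it is positive on the expanding line and negative on the contracting one. Every orbit of the circle flow tends to such zeros in both time directions. By monotonicity, $Q$ takes both signs at every point.
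\end{proof}

The reflection $\iota(x,y)=(x,-y)$ reverses $Y_*$. Applying Lemma~\ref{l:saddle} to $H_*\circ\varpi$, replacing $Q$ by $Q-\iota^*Q$, and normalizing, we obtain a normalized conical form $Q_*$ with
\[
\LL_{Y_*}Q_*>0,\qquad \iota^*Q_*=-Q_*.
\]
We fix it for the rest of the paper. The next lemma connects the cusp to an ordinary hyperbolic picture.

\begin{Lemma}\label{l:square}
For all $a,\kappa>0$ there are a function $H$ and an indefinite form $Q$, smooth and invariant under $w\mapsto-w$ on a punctured neighborhood of the square $[-a,a]^2$, such that $\LL_{X_H}Q>0$ and:
\begin{itemize}
\item near the origin, $H=\frac14H_*\circ\varpi$ and $Q=Q_*$;
\item near the boundary, $Q=dp\,dq$ and $H=F(p)-F(q)$, with $F''>\kappa|F'|$.
\end{itemize}
Moreover, there is a continuous map $v:\R^2\setminus\{0\}\to\R^2$ with $v(-w)=v(w)$ and $Q_*(v)>0$.
\end{Lemma}

\begin{proof}
Choose a smooth path of saddles $r^{d_s}h_s(\theta)$, equal to $H_*\circ\varpi$ for $s\leq-1$ and to $p^2-q^2$ for $s\geq0$, with $d_s>2$ for $s<0$. The condition $\LL_XQ>0$ is open, and it is convex in $Q$. Lemma~\ref{l:saddle} and a partition of unity thus give a smooth path of indefinite conical forms $Q_s$ satisfying it, equal to $Q_*$ for $s\leq-1$ and to $dp\,dq$ for $s\geq0$. The map $v$ is obtained by continuing the constant vector $(1,1)$ along this path.

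Let $F$ be even, with $F''>\kappa|F'|$ and $F(p)=p^2$ for $|p|\leq2r_0$, where $r_0$ is small. For $r\geq r_0$ put $H=F(p)-F(q)$ and $Q=dp\,dq$. For $r\leq r_0$ put $s(r)=\nu\log(r/r_0)$ and
\[
H=r_0^2\exp\Big(\int_{r_0}^r d_{s(\rho)}\frac{d\rho}{\rho}\Big)h_{s(r)}(\theta),\qquad Q=Q_{s(r)}.
\]
Rescale any circle $\{r=\mathrm{const}\}$ to the unit circle and divide $H$ by a positive constant. Along this circle, the 2-jet of $H$ and the 1-jet of $Q$ are then within $O(\nu)$ of those of the corresponding homogeneous pair. Hence $\LL_{X_H}Q>0$ for small $\nu>0$. Near the origin $H$ is a positive multiple of $H_*\circ\varpi$, and we multiply $H$ and $F$ by a constant to make this multiple $\frac14$.
\end{proof}

\subsection{Saddle-nodes}
Let $D$ be a disk of radius at most $1$ centered at the origin of the $(x,y)$-plane. Consider on $\R/\Z\times D$ a smooth vector field
\begin{equation}\label{e:suspension}
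\partial_\vartheta+\delta\,Y_\vartheta,\qquad Y_\vartheta=Y_*+Z_\vartheta,\qquad\delta>0.
\end{equation}
It is in \emph{normal form} when, for all $\vartheta$, we have $Z_\vartheta(0)=0$, the matrix $dZ_\vartheta(0)$ is strictly upper triangular, and $\|Z_\vartheta\|_{C^2}\leq\eta_*$. Here $\eta_*<1/2$ is a small constant that we now fix.

By Taylor's formula, $t^{-1}\Theta_t^*Z_\vartheta$ has $C^2$ norm $O(\eta_*)$ on a fixed annulus, uniformly as $t\to0$. If $\eta_*$ is small enough, homogeneity therefore gives, in the coordinates $w=(p,q)$,
\begin{equation}\label{e:estimates}
\LL_{Y_\vartheta}Q_*\geq c\,r^{2/5}(dp^2+dq^2),\qquad|\partial_w^jY_\vartheta|\leq C\,r^{7/5-j}\quad(j=0,1,2),
\end{equation}
with constants $c,C>0$. We also have, locally in $C^1$,
\begin{equation}\label{e:blowup}
t^{-1}\Theta_t^*Y_\vartheta=a_1(\vartheta)\,y\,\partial_x+a_2(\vartheta)\,x^2\partial_y+O(t),\qquad a_1,a_2>0.
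\end{equation}

Reaching the normal form requires one condition. Suppose only that the return map $\Psi$ of~\eqref{e:suspension} preserves a smooth area form, and that
\begin{equation}\label{e:close}
\delta\leq\eta,\qquad\|Z_\vartheta\|_{C^2}\leq\eta\quad\forall\vartheta,
\end{equation}
where $\eta$ is sufficiently small in terms of $\eta_*$ and $D$. Let $\eta_1\leq\eta$ bound the 1-jets of the $Z_\vartheta$ at the origin. On a slightly smaller disk, the map $G=(G^x,G^y)=(\Psi-\id)/\delta$ is $O(\eta)$-close to $Y_*$ in $C^2$. For $Y_*$, the equations $G^x=0$ and $\det dG=0$ read $y=0$ and $-2x=0$. So they have a unique solution $z_0$ near the origin, and $z_0=O(\eta_1+\delta)$. We define
\begin{equation}\label{e:Delta}
\Delta=G^y(z_0).
\end{equation}

\begin{Lemma}\label{l:normal}
If $\Delta=0$, a change of variables that preserves $\vartheta$ and is affine in $(x,y)$ puts~\eqref{e:suspension} in normal form on a slightly smaller disk. For each $\vartheta$ it is $O(\eta_1+\delta)$-close to the identity. It depends continuously on the vector field, for the $C^2$ topology on both.
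\end{Lemma}

\begin{proof}
The point $z_0$ is fixed by $\Psi$, so it lies on a 1-periodic solution $z(\vartheta)$. Since $\det dG(z_0)=0$, the linearized equation has a periodic solution $v_1(\vartheta)=(1,0)+O(\eta_1+\delta)$, which we normalize by $v_1^x(0)=1$. Since $\det d\Psi(z_0)=1$, the Wronskian $W(\vartheta)=\exp\int_0^\vartheta\delta\operatorname{tr}dY$ is periodic too. Let $\Lambda(\vartheta)$ be the matrix with columns $v_1$ and $(0,W/v_1^x)$, and substitute $z(\vartheta)+\Lambda(\vartheta)\tilde z$ for $(x,y)$. The new field is
\[
\tilde Y_\vartheta(\tilde z)=\Lambda^{-1}\big(Y_\vartheta(z+\Lambda\tilde z)-Y_\vartheta(z)\big)-\delta^{-1}\Lambda^{-1}\Lambda'\tilde z.
\]
It vanishes at the origin. Its linear part there annihilates $(1,0)$ and has trace zero, so it is strictly upper triangular. Finally, $dY_*(0)$ annihilates $(1,0)$ and has trace zero, so $\Lambda'=O(\delta\eta)$. Hence $\tilde Y_\vartheta-Y_*=O(\eta)$ in $C^2$. The continuity follows from the differential equations satisfied by $z$, $v_1$, and $W$.
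\end{proof}

\subsection{Cusp structures}\label{ss:structures}
A \emph{cusp structure} on a closed 3-manifold $N$ consists of:
\begin{itemize}
\item a number $\delta>0$ and finitely many disjoint solid tori $\R/\Z\times D\subset N$, the union of whose cores is denoted by $\Gamma$;
\item a smooth plane field $E$, equal to $\ker d\vartheta$ on the solid tori;
\item a smooth indefinite form $Q$ on $E|_{N\setminus\Gamma}$, equal to $Q_*$ on the solid tori.
\end{itemize}
A smooth vector field $X$ is \emph{adapted} to it when $X$ is transverse to $E$, is in normal form on the solid tori, and satisfies $\LL_XQ>0$ on $N\setminus\Gamma$. By~\eqref{e:estimates}, the last condition is automatic on the solid tori. So any vector field that is in normal form there, and is sufficiently $C^1$-close to an adapted one, is adapted.

\section{A linked twist in positive curvature}\label{s:model}

\subsection{Smoothing a cone point}
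A spherical cone of angle $2\pi k$ has the metric $(1-\rho^2)^{-1}d\rho^2+\rho^2d\varphi^2$, where $\varphi\in\R/2\pi k\Z$ and $\rho$ is the sine of the distance to the tip. Fix $\rho_0<1$. Let $e$ be a smooth even function that vanishes for $\rho\geq\rho_0$ and satisfies $e(0)=k-1$. We require that $e'(\rho)/\rho$ not vanish on $[0,\rho_0)$, and that $|e'|$ be non-increasing near $\rho_0$. The metric
\[
L(\rho)^2d\rho^2+\rho^2d\varphi^2,\qquad L=(1-\rho^2)^{-1/2}+e,
\]
is smooth at the tip and has curvature $L'/(\rho L^3)$. We call $\{\rho<\rho_0\}$ a \emph{cap}.

A geodesic meets the cap exactly when its Clairaut constant $c=\rho^2\dot\varphi$ satisfies $|c|<\rho_0$. It leaves the cap as it would have left the cone, but rotated about the axis by an angle $\tau(c)$. This angle is odd in $c$, and for $c>0$
\[
\tau(c)=2\int_c^{\rho_0}\frac{c\,e(\rho)\,d\rho}{\rho\sqrt{\rho^2-c^2}}=2\int_0^{\pi/2}e\Big(\frac{c}{\cos u}\Big)du,
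\qquad
\tau'(c)=2\int_c^{\rho_0}\frac{e'(\rho)\,d\rho}{\sqrt{\rho^2-c^2}}.
\]
Thus $\tau(0^\pm)=\pm\pi(k-1)$, and $\tau'$ extends continuously and without zeros to $(-\rho_0,\rho_0)$. Near $\rho_0$ we have $|e|\leq(\rho_0-\rho)|e'|$, and so
\begin{equation}\label{e:edge}
\tau(c)/\tau'(c)\to0\qquad\text{as }|c|\to\rho_0.
\end{equation}

We use two kinds of caps, both positively curved.

The \emph{large cap} has $k=2$ and $\rho_0=b:=9/10$. We choose $e$ with $0<-e'/\rho<(1-\rho^2)^{-3/2}$ on $[0,b)$. This is compatible with $e(0)=1$ because $(1-b^2)^{-1/2}-1>1$. The angle, denoted $\tau_3$, is smooth modulo $2\pi$, and $\tau_3'<0$.

A \emph{small cap} has $k=1/2$ and $\rho_0=\epsilon$. We take $e(\rho)=e_0(\rho/\epsilon)$, where $e_0$ is fixed and increases from $-1/2$ to $0$ on $[0,1]$. The angle, denoted $\tau_1$, is a fixed function of $c/\epsilon$. It is smooth modulo $\pi$, and $\tau_1'>0$.

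\subsection{The model surface}
Take the double cover of the closed northern unit hemisphere, branched at the pole. Its boundary is a geodesic, parametrized by the longitude $\varphi\in\R/4\pi\Z$. Glue the boundary to itself by $\varphi\sim-\varphi$. We obtain a sphere of curvature one with three cone points. The pole has angle $4\pi$. The image of the boundary is a geodesic segment $0\leq\varphi\leq2\pi$, which we call the \emph{seam}, and its two endpoints have angle $\pi$.

Replace the first cone point by the large cap and the other two by small caps. The caps have disjoint closures when $b^2+\epsilon^2<1$. The result is a smooth positively curved metric $g_0$ on a sphere. We denote by $N$ its bundle of tangent rays, which we identify with the unit tangent bundle of every metric, and by $X_0$ the geodesic vector field of $g_0$.

The complement of the caps develops onto the unit sphere $S^2\subset\R^3$. The seam goes to the equator, and both of its endpoints go to $(1,0,0)$. The holonomy is generated by the half-turn $R=\mathrm{diag}(1,-1,-1)$. Outside the caps, a geodesic therefore has an angular momentum
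\[
m=(m_1,m_2,m_3)\in S^2,
\]
which is locally constant in time and well defined up to $R$. The differential $dm$ identifies $TN/\R X_0$ with $T_mS^2$.

For $i\in\{1,3\}$, let $\psi_i$ be the angle of rotation about the $i$-th axis. We give the sphere of momenta the area form $\omega=dm_1\wedge d\psi_1=dm_3\wedge d\psi_3$. Consider the bands
\[
A_1=\{|m_1|\leq\epsilon\},\qquad A_3=\{|m_3|\leq b\}.
\]
A passage through a small cap changes $m$ by the map $T_1$, and a passage through the large cap changes it by $T_3$, where
\[
T_i(\psi_i,m_i)=(\psi_i+\tau_i(m_i),m_i).
\]
The map $T_i$ is supported in $A_i$. The map $T_3$ commutes with $R$, and $T_1$ is defined modulo $R$.

Let $\BB$ be the closure of the complement of the two bands. It consists of four bigons, one of which is $B=\{m_1\geq\epsilon,\ m_3\geq b\}$. The group $\mathsf G=\{\pm\id,\pm R\}$ permutes them simply transitively, and $-\id$ corresponds to the reversal of geodesics. The geodesics with $m\in\BB$ miss the caps. They are closed of length $4\pi$, and cross the seam four times per period. They fill two solid tori in $N$, each fibered over $B$, which are exchanged by the reversal.

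\subsection{An invariant cone field}

\begin{Prop}\label{p:cones}
For small $\epsilon$ there are a point $m_*$ in the interior of $B$, a smooth $\mathsf G$-invariant function $H$ near $\BB$, and smooth transverse $\mathsf G$-invariant line fields $\ell_1,\ell_3$ on $S^2\setminus\mathsf Gm_*$, whose normalized form $Q$ has the following properties.
\begin{itemize}
\item[$(i)$] On $A_i$ we have $\ell_i=\ker dm_i$ and $T_i^*Q-Q=c_i\,dm_i^2$, with $c_i>0$ in the interior of $A_i$.
\item[$(ii)$] On $\BB\setminus\mathsf Gm_*$ we have $\LL_{X_H}Q>0$.
\item[$(iii)$] In some Darboux coordinates $(x,y)\in D$ centered at $m_*$, we have $H=\frac14H_*$ and $Q=Q_*$.
\end{itemize}
\end{Prop}

\begin{proof}
\emph{The bands.} On $A_i$ we set $\ell_i=\ker dm_i$, and we write the other line field as $\ker(d\psi_i-\sigma_i\,dm_i)$. Then
\[
Q=dm_1\,(d\psi_1-\sigma_1dm_1)\ \text{ on }A_1,\qquad Q=-(d\psi_3-\sigma_3dm_3)\,dm_3\ \text{ on }A_3.
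\]
Since $\tau_1'>0>\tau_3'$, property (i) follows from
\begin{equation}\label{e:twist}
|\sigma_i\circ T_i-\sigma_i|<|\tau_i'|\qquad\text{in the interior of }A_i.
\end{equation}
Write $\|\tau_1\|$ for the distance from $\tau_1$ to $\pi\Z$, and $\|\tau_3\|$ for the distance from $\tau_3$ to $2\pi\Z$.

On $A_1\cap A_3$ the slopes are prescribed. The prescribed $\sigma_3$ is the slope of the circles $\{m_1=\mathrm{const}\}$, and it vanishes on $\{m_1=0\}$. Multiplying it by an even cutoff function of $m_1/\epsilon$, we get an extension $\sigma_3^0$ to $A_3$ with $|\sigma_3^0|\leq C\epsilon$ and $|\partial_{\psi_3}\sigma_3^0|\leq C$. Here $C$ is independent of $\epsilon$. The left side of~\eqref{e:twist} is then at most $2C\min\{\epsilon,\|\tau_3\|\}$. So~\eqref{e:twist} holds near $\partial A_3$ by~\eqref{e:edge}, and it holds elsewhere once $\epsilon$ is small.

Likewise, a fixed even cutoff function of $m_3$ extends the prescribed $\sigma_1$ to a function $\sigma_1^0$ on $A_1$ with $|\partial_{\psi_1}\sigma_1^0|\leq C$. By scaling and~\eqref{e:edge} we have $\|\tau_1\|\leq C\epsilon|\tau_1'|$, so~\eqref{e:twist} holds for small $\epsilon$. We now fix $\epsilon$.

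\emph{The bigons.} Choose $a$ so that $\varpi([-a,a]^2)$ and $B$ have the same area. Both are disks with two convex corners. By Moser's argument there is a symplectomorphism between neighborhoods of them that takes the side $\{q=\pm a\}$ to $\{m_3=b\}$ and the side $\{p=\pm a\}$ to $\{m_1=\epsilon\}$. Let $m_*$ be the image of the origin. Transport to $B$ the function $H$ and the null lines of the form $Q$ of Lemma~\ref{l:square}. Near $\partial B$ these lines are $\ell_1=\ker dp$ and $\ell_3=\ker dq$. The field $X_H$ turns $\ell_3$ positively and $\ell_1$ negatively.

On the side $\{m_3=b\}$ we have $H=F(p(\psi_3))-F(a)$. Hence $\partial_{\psi_3}^2H=F''p'^2+F'p''>0$, provided $\kappa$ was chosen large. By~\eqref{e:turn}, along this side $X_H$ also turns $\ker dm_3$ positively. Near the side, $\ell_3$ has a slope $\sigma=O(|m_3-b|)$ with respect to $\ker dm_3$. We replace $\sigma$ by $\chi(m_3)\sigma$. Here $\chi$ vanishes on a neighborhood of $(-\infty,b]$, equals $1$ on $[b+\nu,\infty)$, takes values in $[0,1]$, and satisfies $|(m_3-b)\chi'|\leq\nu$. Such a function exists for every $\nu>0$. By~\eqref{e:turn}, the new turning rate is a convex combination of two positive ones, up to an error $O(\nu)$. For small $\nu$ it is positive, and transversality to $\ell_1$ persists.

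We treat $\ell_1$ near the other side in the same way, using $\partial_{\psi_1}^2H<0$. Now $\ell_i=\ker dm_i$ near $B\cap A_i$. We extend everything to a neighborhood of $\BB$ by means of $\mathsf G$. The signs of the turning rates are preserved, because $-\id$ reverses both $\omega$ and $X_H$. This gives (ii) and (iii).

\emph{Gluing.} On a collar of $\partial A_i$ in $A_i$, the line fields just built and the prescribed ones on $A_1\cap A_3$ define a smooth slope $\sigma_i^1$. Put $\sigma_i=\chi_i\sigma_i^1+(1-\chi_i)\sigma_i^0$, where $\chi_i$ is an even cutoff function of $m_i$ that equals $1$ near $\partial A_i$ and is supported in a thinner collar. The derivative $\partial_{\psi_i}\sigma_i$ is bounded independently of the width of this collar. If the width is small, \eqref{e:edge} shows that~\eqref{e:twist} still holds. The resulting line fields fit together smoothly.
\end{proof}

Fix a plane field $E$ on $N$ transverse to $X_0$. Let $\Gamma_0$ be the union of the two closed orbits with $m\in\mathsf Gm_*$. We turn $Q$ into a form $Q_0$ on $E|_{N\setminus\Gamma_0}$. Away from the caps we set $Q_0=m^*Q$. Over a disk slightly larger than a cap, let $m_-$ and $m_+=T_i\circ m_-$ be the momenta at entry and exit, and set
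\[
Q_0=(1-\lambda)\,m_-^*Q+\lambda\,m_+^*Q.
\]
Here $\lambda$ is smooth and non-decreasing along the flow. On the geodesics that meet the closed cap, it equals $0$ near the entry and $1$ near the exit. The form $Q_0$ is smooth, and it is indefinite since it lies between two indefinite forms. By Proposition~\ref{p:cones}(i),
\begin{equation}\label{e:weak}
P_0:=\LL_{X_0}Q_0\geq0.
\end{equation}

\subsection{Neutral Jacobi fields}
A non-zero orbit $\xi(t)\in E|_{N\setminus\Gamma_0}$ of the linearized flow is \emph{neutral} on an interval when $Q_0(\xi(t))$ is constant there. For a full passage through a cap, this means that $dm_i(\xi)=0$ at the entry, and hence at the exit. On such vectors $dT_i$ is an isometry. Therefore
\begin{equation}\label{e:norm}
C^{-1}\leq|\xi(t)|/|\xi(t')|\leq C
\end{equation}
on every interval where $\xi$ is neutral, with a uniform constant $C$.

We describe an unoriented crossing of the seam by its position $\varphi\in(0,2\pi)$ and its angle $\zeta\in(0,\pi)$. Then $|m_3|=|\cos\zeta|$. Let $\CC=[\epsilon,2\pi-\epsilon]\times[\epsilon,\pi-\epsilon]$.

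\begin{Lemma}\label{l:neutral}
There is $b'<b$ with the following property. If $\xi$ is neutral on all of $\R$, its geodesic misses the small caps and crosses the seam in the interior of $\CC$. Moreover, one of the following holds:
\begin{itemize}
\item[$(a)$] $m\in\BB$;
\item[$(b)$] $|m_3|\leq b'$ and $dm_3(\xi)=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
If the geodesic met caps of both kinds, there would be two consecutive passages of different kinds. Between them we would have $m\in A_1\cap A_3$ and $dm_1(\xi)=dm_3(\xi)=0$, which forces $\xi=0$.

Suppose that it meets only small caps. Then it meets one at every turn, and each time $\psi_1$ advances by the same angle $\tau_1\notin\pi\Z$. Since it misses the large cap, we always have $|m_3|\geq9/10$. This confines $\psi_1$ to an arc of $\R/\pi\Z$ of length less than $\pi/3$. No orbit of a non-trivial rotation lies in such an arc. So the geodesic misses the small caps.

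If it also misses the large cap, we are in case (a). Otherwise $|m_3|<b$ is constant and $dm_3(\xi)=0$. In the development, the longitude of every second crossing of the seam advances by $2\tau_3(m_3)$. If $|m_3|$ is close to $b$, then $0<|\tau_3|<\epsilon$, and some crossing falls in a small cap. This gives $b'$.

In both cases the crossings are at distance at least $\arcsin\epsilon>\epsilon$ from the ends of the seam, and $\sin\zeta\geq\epsilon$.
\end{proof}

\subsection{Conformal perturbations along the seam}
Use longitude $\varphi$ and latitude $h$ as coordinates near the seam. Consider smooth functions $f$ supported in the strip $[\epsilon/2,2\pi-\epsilon/2]\times[-h_0,h_0]$, where $h_0\ll\epsilon^2$. For $(\varphi,\zeta)\in\CC$, let $If(\varphi,\zeta)$ be the integral of $f$ along the great circle arc that crosses the strip with these data.

\begin{Lemma}\label{l:dense}
The functions $If$ are dense in $C^3(\CC)$.
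\end{Lemma}

\begin{proof}
Put $c=\cot\zeta$ and $u=\tan h$. Along the arc, the longitude is $\varphi+\arcsin(cu)$ and the length element is $dh/(\sin\zeta\sqrt{1-c^2u^2})$. Take $f=v(\varphi)\,\varrho^{(j)}(\tan h)/\cos^2h$, and let $\varrho$ run through an approximate identity. Then $If$ converges in $C^3(\CC)$ to
\[
\frac{(-c)^j}{\sin\zeta}\,D_jv(\varphi),\qquad\text{where }D_jv(\varphi)=\frac{d^j}{ds^j}\Big|_{s=0}\frac{v(\varphi+\arcsin s)}{\sqrt{1-s^2}}.
\]
The operator $D_j$ is a monic differential operator with constant coefficients. So $D_jv$ can be any smooth function on $[\epsilon,2\pi-\epsilon]$. The closure of the range of $I$ thus contains every polynomial in $(\varphi,c)$ divided by $\sin\zeta$, and Weierstrass' theorem concludes the proof.
\end{proof}

We recall the first order effect of $f$. For the metric $e^{2\delta f}g_0$, the distance between two points on opposite sides of the strip changes by $\delta\,If+O(\delta^2)$. This distance is a generating function for the map that sends incoming geodesics to outgoing ones. Hence that map is $\id\pm\delta X_{If}+O(\delta^2)$, where $If$ is read locally as a function of $m$. The sign is universal, and we absorb it in the definition of $I$. The computation applies to all geodesics that miss the small caps, including those tangent to them, since along such geodesics $g_0$ agrees with the round metric to infinite order in the strip.

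\section{Proof of the main results}

\subsection{Flows with cusps}\label{ss:proofD}
Let $X^s$ be as in Theorem~\ref{t:D}. We work on a double cover $\hat N$ of $N$ branched along $\Gamma$. Over $N\setminus\Gamma$, its points are the connected components of the cones $\{Q>0\}$. By the last assertion of Lemma~\ref{l:square}, over each solid torus this cover is $\id\times\varpi$. Adding the cores $\hat\Gamma$, with local coordinates $(\vartheta,p,q)$, we obtain a closed smooth manifold. By~\eqref{e:estimates}, the $X^s$ lift to $C^1$ vector fields that are smooth away from $\hat\Gamma$.

Fix a Riemannian metric on $\hat N$ that is invariant under the deck transformation and equals $d\vartheta^2+dp^2+dq^2$ near $\hat\Gamma$. Extend $r$ to a smooth positive function on $\hat N\setminus\hat\Gamma$. For $u\in\hat N$, let $\Sigma_u$ be the image under the exponential map of a small disk in $E_u$. These disks are uniformly transverse to all the $X^s$.

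Let $u(t)$ be an orbit of $X^s$ and $v\in\Sigma_{u(0)}$. As long as it stays close, the $X^{s'}$-orbit of $v$ has a unique increasing reparametrization $v(t)=\exp_{u(t)}\xi(t)$ with $\xi(t)\in E_{u(t)}$. We say that $v$ is a \emph{$\varrho$-follower} of $u(0)$ when $|\xi(t)|\leq\varrho$ for all $t\in\R$.

\begin{Lemma}\label{l:expansive}
There is $\varrho_0>0$ such that, for $s=s'$, the only $\varrho_0$-follower of a point is the point itself.
\end{Lemma}

\begin{proof}
Otherwise there are parameters $s_n\to s$ and pairs $(u_n,\xi_n)$ with $0<d_n:=\sup_t|\xi_n(t)|\to0$. Shift time so that $|\xi_n(0)|\geq d_n/2$. After passing to a subsequence, we are in one of two cases.

\emph{Case 1: $d_n/r(u_n(0))\to0$.} Use the time $\tau=\int r^{2/5}dt$. By~\eqref{e:estimates} we have $|dr/d\tau|\leq Cr$, and $\tau$ ranges over all of $\R$. So $|\xi_n|/r\to0$ uniformly on each interval $|\tau|\leq S$. There $\xi_n$ solves the linearized equation up to a relative error $O(|\xi_n|/r)$. By~\eqref{e:estimates} near $\hat\Gamma$, and by compactness elsewhere, for large $n$
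\[
\Big|\frac{d|\xi_n|}{d\tau}\Big|\leq C|\xi_n|,\qquad\frac{d}{d\tau}Q(\xi_n)\geq c\,|\xi_n|^2,\qquad|Q(\xi_n)|\leq C|\xi_n|^2,
\]
with constants independent of $S$. Thus $Q(\xi_n)$ increases by at least $2c'd_n^2$ on $[-1,1]$, for some $c'>0$. Either it is at least $c'd_n^2$ at $\tau=1$, or it is at most $-c'd_n^2$ at $\tau=-1$. From there $|Q(\xi_n)|$ grows at a definite exponential rate, forward or backward respectively. For large $S$ this contradicts $|Q(\xi_n)|\leq Cd_n^2$.

\emph{Case 2: $r(u_n(0))/d_n$ is bounded.} Divide the coordinates $(p,q)$ by $d_n$ and multiply time by $\delta d_n^{2/5}$. The angle $\vartheta$ becomes a fast variable. By~\eqref{e:blowup} and the averaging theorem, a subsequence of the pairs converges to two trajectories of the lift of $\bar a_1y\,\partial_x+\bar a_2x^2\partial_y$, where $\bar a_1,\bar a_2>0$ are the mean values. The Hamiltonian of this lift is a saddle of degree $12/5$. The two trajectories start at distance at least $1/2$ and stay at distance at most $1$. This contradicts Lemma~\ref{l:saddle}(ii).
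\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:D}]
Let $P$ be the linearized return map of a closed orbit in $N\setminus\Gamma$. The form $P^*Q-Q$ is positive definite. Its Hermitian extension takes the value $(|\lambda|^2-1)Q(\xi)$ on an eigenvector $\xi$ with eigenvalue $\lambda$. Hence $|\lambda|\neq1$, and the orbit is hyperbolic.

Fix $\varrho\ll\varrho_0$. Two $\varrho$-followers of a point for the same $X^{s'}$ have orbits that stay $O(\varrho)$-close after reparametrization. By Lemma~\ref{l:expansive} they lie on a short orbit segment. As they belong to the same transverse disk, they coincide. By compactness and the same lemma, there is $\nu>0$ such that, for $|s-s'|\leq\nu$, every $\varrho$-follower is a $\varrho/2$-follower.

Let $u\notin\hat\Gamma$ lie on a closed orbit of $X^s$. Consider the set of $s'\in[0,1]$ with $|s-s'|\leq\nu$ for which $u$ has a $\varrho$-follower. It is closed and contains $s$. A follower is periodic, by uniqueness. It is not in $\hat\Gamma$, because the cores are also orbits of $X^s$ and Lemma~\ref{l:expansive} applies. So it is hyperbolic and persists when $s'$ varies. Since it is a $\varrho/2$-follower, its continuation is a $\varrho$-follower. Our set is therefore open, and it is the whole interval.

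Assume that the closed orbits of $X^s$ are dense and that $|s-s'|\leq\nu$. Passing to limits, every $u\in\hat N$ has a unique $\varrho$-follower $\kappa(u)$. The map $\kappa$ has a closed graph, so it is continuous. It commutes with the deck transformation. It maps each orbit of $X^s$ onto an orbit of $X^{s'}$, with speed bounded above and below.

If $\kappa(u)=\kappa(u')$, the orbits of $u$ and $u'$ stay $2\varrho$-close after reparametrization. By Lemma~\ref{l:expansive}, $u$ and $u'$ lie on a short orbit segment, on which $\kappa$ is injective. So $\kappa$ is injective. Being close to the identity, it is a homeomorphism by invariance of domain. It descends to an orbit equivalence on $N$. In particular the closed orbits of $X^{s'}$ are dense too, and finitely many such steps cover $[0,1]$.
\end{proof}

\subsection{Geodesic flows}\label{ss:proofA}

\begin{Prop}\label{p:adapted}
There are a $C^3$-open set $\UU$ of positively curved metrics, a hypersurface $\HH\subset\UU$, a metric $g_*\in\HH$, and a cusp structure on $N$ with the following property. For every $g\in\HH$, a time change and a smooth conjugacy turn the geodesic vector field of $g$ into an adapted vector field $\tilde X^g$, and the segment from $\tilde X^{g_*}$ to $\tilde X^g$ consists of adapted vector fields. The cores correspond to the two orientations of one closed geodesic.
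\end{Prop}

\begin{proof}
Let $D$ be the disk in Proposition~\ref{p:cones}(iii), shrunk so that it lies in the interior of $B$. The closed orbits of $X_0$ with momentum in $D$ fill a solid torus with coordinates $(\vartheta,x,y)\in\R/\Z\times D$, in which $4\pi X_0=\partial_\vartheta$. On the reversed solid torus we always use the coordinates $(-\vartheta,x,-y)$ of the reversed vector. As geodesic flows are reversible and $\iota^*Q_*=-Q_*$, every local statement below holds on both tori. Let $\TT_\lambda$ be the union of the two solid tori over $\lambda D$. We take $E=\ker d\vartheta$ on $\TT_1$.

\emph{Step 1: the conformal factor.}
Choose a smooth function $J$ on $\CC$ that equals $H\circ m$ near the crossings with $m\in\BB$, and equals $\varphi^2$ near $\{|\cos\zeta|\leq b'\}$. These two compact sets are disjoint, and $H\circ m$ is well defined because $H$ is $\mathsf G$-invariant. By Lemma~\ref{l:dense} there is a function $f$ with $If-J$ as small as we wish in $C^3$. We also require the 2-jet of $If-J$ to vanish at the four crossings of $\Gamma_0$. This is possible because a dense linear subspace is dense in every closed affine subspace of finite codimension. Similarly, choose $f_1$ so that $If_1$ is $C^3$-close to $x/4$ near these four crossings.

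If the approximation is good enough, then
\begin{equation}\label{e:gain}
(\LL_{X_{If}}Q)(dm(\xi))\geq c\,|\xi|^2
\end{equation}
at every crossing of every Jacobi field $\xi$ that is neutral on $\R$ and lies over the compact $X_0$-invariant set $K=\overline{N\setminus\TT_{1/4}}$. In case (a) of Lemma~\ref{l:neutral}, this follows from Proposition~\ref{p:cones}(ii). In case (b), $dm(\xi)$ is a multiple of $\partial_{\psi_3}=\pm\partial_\varphi$, and by~\eqref{e:turn} we have $(\LL_{X_{If}}Q)(\partial_{\psi_3})=\partial_\varphi^2If$, which is close to $2$.

\emph{Step 2: the saddle-node.}
Consider the metrics $e^{2\delta(f+\mu f_1)}g_0$, for small $\delta$ and $\mu$. On the solid torus, after a time change, their geodesic vector fields are
\[
\partial_\vartheta+\delta(V_\vartheta+\mu V^1_\vartheta)+O(\delta^2).
\]
The mean $\bar V$ of $V_\vartheta$ is the Hamiltonian vector field of the sum of $If$ over the four crossings. Hence $\bar V-Y_*$ is $C^2$-small and has vanishing 1-jet at the origin. Likewise the mean of $V^1_\vartheta$ is close to $\partial_y$. Apply the averaging change of variables $\id-\delta\int_0^\vartheta(V-\bar V)$. The field takes the form~\eqref{e:suspension}, with $Y_\vartheta=\bar V+\mu V^1_\vartheta+O(\delta)$, and~\eqref{e:close} holds with strict inequalities.

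The number $\Delta$ in~\eqref{e:Delta} is a smooth function of $(\delta,\mu)$, up to $\delta=0$. At $(0,0)$ it vanishes, and $\partial_\mu\Delta$ is close to $1$. So $\Delta=0$ along a smooth curve $\mu(\delta)=O(\delta)$. Let $g_\delta$ be the corresponding metric and $X_\delta$ its geodesic vector field. For small $\delta>0$ it is positively curved.

Lemma~\ref{l:normal}, with $\eta_1=O(\delta)$, gives coordinates in which a time change of $X_\delta$ is in normal form. They are $O(\delta)$-close to the original ones. Let $Q^{\mathrm{in}}$ be the form that equals $Q_*$ in these coordinates. By~\eqref{e:estimates}, $\LL_{X_\delta}Q^{\mathrm{in}}>0$ on $\TT_{1/2}$ away from the new cores. On $K\cap\TT_{1/2}$ we have
\begin{equation}\label{e:inner}
Q^{\mathrm{in}}=Q_0+O(\delta),\qquad\LL_{X_\delta}Q^{\mathrm{in}}\geq c\,\delta.
\end{equation}

\emph{Step 3: strict monotonicity on $K$.}
Let $\phi^\delta_t$ be the linearized flow of $X_\delta$ on $E$. Write $\LL_{X_\delta}Q_0=P_0+\delta P_1+O(\delta^2)$, where $P_1$ is supported over the strip. For fixed $T$ we have, on $K$,
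\[
(\phi^\delta_T)^*Q_0-Q_0=S_T+\delta S_T'+O(\delta^2).
\]
By~\eqref{e:weak}, $S_T\geq0$, and $S_T(\xi)=0$ exactly when $\xi$ is zero or neutral on $[0,T]$. The non-negative function $P_0$ on the total space of $E$ has vanishing differential at its zeros. For such $\xi$ we therefore get
\[
S_T'(\xi)=\int_0^TP_1(\phi^0_t\xi)\,dt.
\]

We claim that, for some $T$, this integral is positive for all unit vectors $\xi$ over $K$ that are neutral on $[0,T]$. If not, take counterexamples with $T\to\infty$. By~\eqref{e:norm}, their time averages accumulate on an invariant probability measure with compact support in $E|_K$ minus the zero section. This measure is carried by vectors that are neutral on $\R$, and the integral of $P_1$ against it is non-positive. But along such a vector, the integral of $P_1$ across the strip is the left side of~\eqref{e:gain}. Since the seam is crossed at bounded intervals, all Birkhoff averages of $P_1$ on the support are positive. This contradiction proves the claim.

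Fix such a $T$. Then $S_T+\delta S_T'+O(\delta^2)\geq c\,\delta$ on unit vectors, for small $\delta$. So the form $Q^{\mathrm{out}}=\frac1T\int_0^T(\phi^\delta_t)^*Q_0\,dt$ satisfies
\begin{equation}\label{e:outer}
\LL_{X_\delta}Q^{\mathrm{out}}\geq c\,\delta/T\qquad\text{on }K.
\end{equation}
It is indefinite, because for $\delta=0$ it lies between $Q_0$ and $(\phi^0_T)^*Q_0$. On $K\cap\TT_{1/2}$ it equals $Q_0+O(\delta)$, since $Q_0$ is invariant under $\phi_t^0$ there.

Let $\chi(x,y)$ be a cutoff function equal to $1$ near $\TT_{1/4}$ and supported in the interior of $\TT_{1/2}$. Put $Q=\chi Q^{\mathrm{in}}+(1-\chi)Q^{\mathrm{out}}$. Since $X_0\chi=0$, we have $(X_\delta\chi)(Q^{\mathrm{in}}-Q^{\mathrm{out}})=O(\delta^2)$. By~\eqref{e:inner} and~\eqref{e:outer}, for small $\delta$ the form $Q$ is indefinite and $\LL_{X_\delta}Q>0$ away from the cores. We fix such a $\delta$ and set $g_*=g_\delta$. The solid tori over $\frac18D$ in the new coordinates, together with $E$ and $Q$, form a cusp structure. A time change $\tilde X^{g_*}$ of $X_\delta$ is adapted to it.

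\emph{Step 4: the hypersurface.}
If $g$ is $C^3$-close to $g_*$, its geodesic vector field is $C^2$-close to $X_\delta$. So it still satisfies~\eqref{e:close} in the averaged coordinates of Step~2, and~\eqref{e:Delta} defines $\Delta(g)$ on a $C^3$-neighborhood $\UU$ of $g_*$. By the implicit function theorem, $\Delta$ is smooth along smooth families. Both $\Delta$ and the derivative in~\eqref{e:transverse} are $C^3$-continuous, as they involve at most two derivatives of the flow. That derivative is positive at $g_*$, and hence on $\UU$ after shrinking it. We set $\HH=\Delta^{-1}(0)$.

For $g\in\HH$, Lemma~\ref{l:normal} gives normalizing coordinates that are $C^2$-close to those of $g_*$. Cutting off the transition map between them, we obtain a diffeomorphism of $N$ that is $C^2$-close to the identity. It carries a time change of the geodesic vector field of $g$ to a field $\tilde X^g$ that is $C^1$-close to $\tilde X^{g_*}$ and in normal form on the solid tori. The normal form is a convex condition. If $\UU$ is small, the whole segment from $\tilde X^{g_*}$ to $\tilde X^g$ is therefore adapted, by the remark at the end of Section~\ref{ss:structures}.
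\end{proof}

We use the following special case of the results of Katok and Burns \cite[Section~4 and Theorem~3.6]{KB}; see also \cite{BGa}. Their local ergodicity criterion is applied on relatively compact connected open subsets of $U$, where the monotonicity is uniform.

\begin{Thm}[Katok--Burns]\label{t:KB}
Let $\phi_t$ be a smooth Reeb flow on a closed 3-manifold, and $U$ a connected invariant open set of full volume. Suppose that the contact planes over $U$ carry a continuous indefinite quadratic form $Q$ with $Q(d\phi_t\xi)>Q(\xi)$ for all $t>0$ and $\xi\neq0$. Then the transverse Lyapunov exponents are non-zero almost everywhere, and the flow is Bernoulli with respect to the contact volume.
\hfill\qed
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Let $g\in\HH$, with geodesic vector field $X$. Proposition~\ref{p:adapted} provides a strictly increasing indefinite form on $TN/\R X$, and hence on the contact planes, over the complement of two closed orbits. This complement is connected, so Theorem~\ref{t:KB} applies. The entropy is positive by Pesin's formula. By Katok's closing lemma \cite{Kat}, in its version for flows \cite{LY}, the support of a hyperbolic invariant measure lies in the closure of the closed orbits. So the closed orbits are dense.
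\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
By Theorem~\ref{t:B}, the closed orbits of $\tilde X^{g_*}$ are dense. Apply Theorem~\ref{t:D} to the segment from $\tilde X^{g_*}$ to $\tilde X^g$. It gives (i), and the hyperbolicity of all closed orbits other than the cores. The linearized return map of a core is unipotent, which completes (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:mechanical}]
On an energy level $\mathcal E>\max\{0,\max V\}$, the Hamiltonian flow is a time change of the geodesic flow of $(1-V/\mathcal E)g$. Smooth time changes preserve ergodicity. Take $V=1-(1-\nu f_1)^{-1}$, with $\nu>0$ small, and $g=(1-V)^{-1}g_*$. At $\mathcal E=1$ the metric $(1-V/\mathcal E)g$ equals $g_*$, and its derivative with respect to $1/\mathcal E$ is $\nu f_1g_*$. By~\eqref{e:transverse}, $\Delta$ has opposite signs at the ends of a short interval of energies around $1$. This remains true for all pairs $C^3$-close to $(g,V)$. For each of them, some energy gives a metric in $\HH$, and Theorem~\ref{t:B} applies.
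\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Approximate $g_*$ and $f_1$ in $C^\infty$ by a real analytic metric $g$ and a real analytic function $f_2$. The function $t\mapsto\Delta(e^{2tf_2}g)$ has a simple zero near $0$. After an affine change of parameter, we get a real analytic family $g_t\in\UU$, $t\in[-1,1]$, that crosses $\HH$ transversally at $t=0$.

In the normalizing coordinates of the metric at $t=0$, a time change of the geodesic vector field of $g_t$ is $\partial_\vartheta+\delta(Y_\vartheta+tW_\vartheta+O(t^2))$. Transversality means that the $t$-derivative of the return map at the fixed point is not in the image of $d\Psi-\id$. In these coordinates that image is the $x$-axis. So $\bar W=\int_0^1W^y_\vartheta(0)\,d\vartheta\neq0$. Replacing $t$ by $-t$ if necessary, we assume $\bar W>0$.

Suppose that there are elliptic closed geodesics of bounded length along a sequence $t\to0^+$. A subsequence converges to an elliptic closed geodesic of the metric at $t=0$. By Theorem~\ref{t:A}(ii), this is an iterate of a core. We thus obtain periodic solutions $(x(\vartheta),y(\vartheta))$ of a fixed integer period, whose maximal norm $\varrho$ tends to $0$. With $a_1,a_2$ as in~\eqref{e:blowup}, they satisfy
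\begin{align*}
\delta^{-1}x'&=a_1(\vartheta)\,y+O(\varrho^2+t),\\
\delta^{-1}y'&=a_2(\vartheta)\,x^2+t\,W^y_\vartheta(0)+O(\varrho|y|+\varrho^3+t\varrho+t^2).
\end{align*}
By the second equation, the oscillation of $y$ is $O(\varrho^2+t)$. Integrating the first over a period gives $y=O(\varrho^2+t)$. Hence $|x|=\varrho+O(\varrho^2+t)$. Integrating the second equation over a period now gives
\[
0=\bar a_2\,\varrho^2+\bar W\,t+o(\varrho^2+t).
\]
This is impossible, since $\bar a_2$, $\bar W$, and $t$ are positive.
\end{proof}

\end{document}
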